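\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\lp}{\preccurlyeq}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Matrix exponential sums and subconvexity for $\GL_{n+1}\times\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the exponential sums over $\GL_n(\Z/q\Z)$ that occur in the relative trace formula for $\GL_{n+1}\times\GL_n$. This gives subconvex bounds in every rank for twists by arbitrary Dirichlet characters, including those of prime conductor.
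\end{abstract}

\section{Introduction}

Fix $n\ge2$. Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $\GL_{n+1}$ and $\GL_n$ over $\Q$, and let $L(s,\pi\times\sigma)$ be the finite part of their Rankin--Selberg $L$-function. For a primitive Dirichlet character $\chi$ of conductor $q$, the convexity bound is
\[L(\tfrac12,\pi\times\sigma\otimes\chi)\ll q^{n(n+1)/4+\varepsilon}.\]

In rank one, such bounds are beaten by combining a trace formula with Weil's estimate for Kloosterman sums. In higher rank the sums run over matrix groups. The basic example $\sum_{x\in\GL_n(\F_p)}\psi(\tr(ax+x^{-1}))$ was estimated in \cite{ET}. Erd\'elyi, Sawin and T\'oth \cite{EST} then showed that its cohomology is pure and is built from classical Kloosterman sums. One wants estimates of this kind that settle analytic problems in all ranks, and subconvexity is a problem where such an estimate has been missing.

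In arbitrary rank, subconvexity is known for $\mathrm U_{n+1}\times\mathrm U_n$ in the depth and spectral aspects (Marshall \cite{Mar}, Nelson \cite{N1}), for standard $L$-functions in archimedean aspects (Nelson \cite{N2}), and for $\GL_{n+1}\times\GL_n$ in the $t$-aspect (Yang \cite{Y}). The closest result to ours is that of Hu and Nelson \cite{HN}. They allow the ramified prime to vary, for definite unitary groups and for levels that are \emph{even} powers of that prime. They leave open the split groups and the odd exponents, and point out that the latter should require estimates for character sums \cite[\S\S1.2, 1.6]{HN}. Twists of prime conductor were treated for $n=2$ by Sharma \cite{Sh}; see \cite{LMS} for trace functions and \cite{SY} for products of two primes.

\vspace{1em}

We treat every rank and every modulus. Put
\[\delta=\frac1{8n+8}\quad\text{if $q$ is prime},\qquad\delta=\frac1{48n+108}\quad\text{otherwise}.\]

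\begin{theorem}\label{thmtwist}
Let $t\in\R$. For every primitive Dirichlet character $\chi$ of conductor $q$,
\[L(\tfrac12+it,\pi\times\sigma\otimes\chi)\ll_{\pi,\sigma,t,\varepsilon}q^{n(n+1)/4-\delta+\varepsilon}.\]
\end{theorem}

Both representations may also vary. Say that $(\pi_p,\sigma_p)$ has \emph{full level} $p^k$ if each of them has a nonzero vector fixed by the principal congruence subgroup of level $p^k$, and the conductor of $\pi_p\times\sigma_p$ is $p^{kn(n+1)}$. This is the largest conductor possible at that level.

\begin{theorem}\label{thmlevel}
Fix a finite set $\Sigma\ni\infty$ of places. Fix the components of $\pi$ and $\sigma$ in $\Sigma$, up to unitary unramified twists at the finite places. Let $q$ be prime to $6$ and to $\Sigma$. Suppose that $(\pi_p,\sigma_p)$ has full level $p^k$ whenever $p^k\,\|\,q$, and that $\pi,\sigma$ are unramified at all other primes outside $\Sigma$. Then
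\[L(\tfrac12,\pi\times\sigma)\ll q^{n(n+1)/4-\delta+\varepsilon},\]
with a constant depending only on $\varepsilon$ and the fixed data.
\end{theorem}

Two comments on the scope:
\begin{enumerate}
\item Neither self-duality nor the Ramanujan conjecture is assumed, and the type of the local components is unrestricted. For example, any two supercuspidals of depth zero form a pair of full level $p$.
\item To our knowledge, these are the first subconvex bounds for such $L$-functions at prime conductor when $n\geq3$. For $n=2$ and twists of prime conductor, the saving $1/16$ of \cite{Sh} is better than ours.
\end{enumerate}

The exponential sums arise as follows. For a pair of full level $p^k$, the Rankin--Selberg pairing singles out an irreducible $\GL_n(\Z_p)$-subrepresentation $\cS$ of $\pi_p$. For $g\in\GL_{n+1}(\Z_p)$, let $\cK(g)\colon\cS\to\cS$ be $\pi_p(g)$ followed by orthogonal projection to $\cS$. Up to normalization, the entries of $\cK(g)$ are the sums
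\[\sum_{h\in\GL_n(\Z/p^k\Z)}W(hg)\,w(h),\]
where $W$ and $w$ are Whittaker functions of $\pi_p$ and $\sigma_p$. Write the last column of $g$ as $\binom bd$ and the last row of $g^{-1}$ as $(c,d')$, with $d,d'$ scalars. Then $g$ is block diagonal exactly when $b=0$ and $c=0$.

\begin{theorem}\label{thmsum}
Let $(\pi_p,\sigma_p)$ be a generic unitary pair of full level $p^k$, with $p\ge5$. In operator norm,
\[\|\cK(g)\|\ll_n p^{-k/12}\gcd(dd',p^k)^{1/4}\gcd(b,c,p^k)^{1/4}.\]
If $k=1$ and both greatest common divisors equal $1$, then $\|\cK(g)\|\ll_np^{-1/2}$.
\end{theorem}

\vspace{1em}

We do not use the theorems of \cite{EST}, but the mechanism is similar: a sum over $\GL_n$ is controlled by sums of rank one. The space $\cS$ lies in an eigenspace of a one-dimensional torus. Modulo $p$, this torus and $g$ lie essentially in a copy of $\GL_2$, or of an extended Heisenberg group. The relevant matrix coefficients of these small groups are Kloosterman sums, Soto-Andrade sums and their relatives, so Weil's bound applies to every constituent that is nontrivial on the root groups. The Rankin--Selberg functional equation shows that $\cS$ is almost orthogonal to the remaining constituents.

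The global strategy, amplification of a period by means of the pretrace formula, is that of \cite{Mar,N1}. The use of the centre of $\GL_n$ comes from \cite{N1}. The idea of controlling the cusp by a mirabolic Eisenstein series and its dual comes from \cite{N2}. What is new is the local theory, which needs neither a parity condition nor a classification of representations, and a short weighted count that carries it to the noncompact quotient.

\vspace{1em}

We do not treat pairs whose conductor drops, nor Eisenstein series. The exponents are not optimized. By Schur orthogonality, for $k=1$ the mean square of the singular values of $\cK(g)$, averaged over $g$, is of order $p^{-n}$. It would be interesting to have a purity theorem like that of \cite{EST} which says when $\|\cK(g)\|\ll p^{-n/2}$.

Section \ref{sloc} constructs $\cS$ and proves Theorem \ref{thmsum}. Section \ref{sglob} proves Theorem \ref{thmlevel} and deduces Theorem \ref{thmtwist}.

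\section{Local arguments}\label{sloc}

Fix $p$ and $k\ge1$. Let $\psi$ be a character of $\Q_p$ that is trivial on $p^k\Z_p$ but not on $p^{k-1}\Z_p$. Write $G_m=\GL_m(\Q_p)$ and $K_m=\GL_m(\Z_p)$. Let $U_m$ be the upper unipotent subgroup and $P_m$ the mirabolic subgroup, whose last row is $(0,\dots,0,1)$. We regard $G_{m-1}$ as the upper left corner of $G_m$. Compact groups have mass one, as does the image of $K_m$ in $U_m\backslash G_m$. Implied constants depend only on the rank.

Let $\Pi$ be a generic irreducible unitary representation of $G_m$, $m\geq2$, in its $\psi$-Whittaker model. By \cite{Be}, an invariant norm is given by
\[\|W\|^2=\int_{U_{m-1}\backslash G_{m-1}}|W|^2.\]
Let $\Pi^{(k)}$ be the space fixed by the principal congruence subgroup $K_m(p^k)$. We assume that $\Pi^{(k)}\neq0$ and that
\begin{equation}\tag{$*$}
\begin{gathered}
p\ge5,\quad\text{or else}\quad k\ge2\text{ and }\Pi=\Pi_0\otimes\chi,\\
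\text{where }\Pi_0^{(k-1)}\ne0\text{ and }\chi(1+p^k\Z_p)=1.
\end{gathered}
\end{equation}
The second alternative is needed only for Theorem \ref{thmtwist}. Let $W\in\Pi^{(k)}$, $a=\diag(p^{e_1},\dots,p^{e_m})$ and $\kappa\in K_m$. Invariance under $U_m\cap K_m(p^k)$ gives
\begin{equation}\label{cone}
W(a\kappa)\ne0\ \Longrightarrow\ e_1\ge\dots\ge e_m.
\end{equation}

Let $\cG_m$ be the representation of $P_m(\Z/p^k)$ induced from the character $\psi$ of $U_m(\Z/p^k)$. We view its elements as functions on $K_{m-1}$, with the $L^2$ norm. Its dimension is $\asymp p^{km(m-1)/2}$.

It is irreducible, by induction on $m$. Indeed, the unipotent radical of $P_m$ acts through the characters given by primitive row vectors. These are permuted transitively by $K_{m-1}$, and the stabilizer $P_{m-1}$ acts on its eigenspace as $\cG_{m-1}$.

Restriction of functions is a $P_m(\Z_p)$-equivariant map $R\colon\Pi^{(k)}\to\cG_m$ of norm at most $1$.

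\begin{lemma}\label{lemtype}
There is an irreducible $K_m$-subrepresentation $\rho\subset\Pi^{(k)}$ such that the adjoint $R^*$ maps $\cG_m$ isometrically into $\rho$. Moreover $\dim\rho\asymp p^{km(m-1)/2}$.
\end{lemma}

\begin{proof}
We first show that $R\ne0$. (For $p>2m$ this is proved in \cite[\S1.3]{ABN}, using types.) By the Iwasawa decomposition there are $W\in\Pi^{(k)}$ and $a$ as in \eqref{cone} with $W(a)\ne0$. Put $W_1=\int_{K_m(p^k)}\Pi(\kappa a)W\,d\kappa$. Each $\kappa\in K_m(p^k)$ is a product $u\kappa'$ of an upper unipotent and a lower triangular element of $K_m(p^k)$. We have $\psi(u)=1$, and $a^{-1}\kappa'a\in K_m(p^k)$ by \eqref{cone}. Hence $W_1(1)=W(a)\ne0$. Choose an irreducible $\rho\subset\Pi^{(k)}$ with $R|_\rho\ne0$. Then $R(\rho)=\cG_m$.

Next we attach a \emph{support} to each irreducible representation of $\GL_m(\Z/p^k)$. It is a multiset of \emph{atoms} whose degrees add up to $m$.
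\begin{itemize}
\item If $k=1$, it is the cuspidal support. The atoms of degree $i$ are the cuspidal representations of $\GL_i(\F_p)$.
\item If $k\ge2$, the elements $1+p^{k-1}X$ act through the characters $\psi(p^{k-1}\tr\xi X)$, where $\xi$ runs over one conjugacy class in $M_m(\F_p)$. The support consists of the irreducible factors of the characteristic polynomial of $\xi$.
\end{itemize}
Let $\rho^\circ$ be the sum of the irreducible $K_{m-1}$-subrepresentations $\eta\subset\rho$ whose support is disjoint from that of $\rho$.

We claim that every $W\in\rho^\circ$, restricted to $G_{m-1}$, is supported on $U_{m-1}K_{m-1}$. Otherwise the functional $W\mapsto W(a)$ is nonzero on some such $\eta$, for some $a\neq1$ as in \eqref{cone} with $e_m=0$. Choose $i<m$ with $e_i>e_{i+1}$. The functional is invariant under the elements $\equiv1\bmod p^{k-1}$ in the unipotent radical of the parabolic of $K_m$ of type $(i,m-i)$.

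If $k=1$, then the map from $\eta$ to the corresponding Jacquet module of $\rho$ is nonzero. It is $\GL_i(\F_p)$-equivariant, and it factors through the Jacquet module of $\eta$ of type $(i,m-1-i)$. So the two supports meet.

If $k\ge2$, then the functional is nonzero on an eigenspace $\rho_\xi$ for which the upper left $(m-1)\times(m-1)$ corner of $\xi$ has the support of $\eta$. The invariance forces $\xi$ to be block upper triangular of type $(i,m-i)$. The characteristic polynomial of its first block then divides those of $\xi$ and of the corner. So again the supports meet. This proves the claim, and shows that $R$ is isometric on $\rho^\circ$.

We now check that $\rho^\circ\ne0$. Every multiset of atoms of total degree $m-1$ is the support of a $K_{m-1}$-constituent of $\cG_m$, and hence of $\rho$. For $k=1$, take the generic representation with that support. For $k\ge2$, note that $\cG_m$ contains the characters attached to all companion matrices. So it suffices to find such a multiset that avoids the support of $\rho$.

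Let $p\ge5$. If some atom of degree $m-1$ is missing from the support of $\rho$, we take that atom. Otherwise the support contains at most two atoms of degree one, and we take $m-1$ copies of a third.

In the second case of $(*)$, the representation $\Pi_0$ has depth less than $k-1$. So only nilpotent $\xi$ occur in $\Pi_0^{(k)}$, since any other $\xi$ is a minimal $K$-type of depth $k-1$ \cite{MP}. Thus the support of $\rho$ consists of copies of one linear polynomial, and we use a different one.

It follows that $R|_\rho$ has norm $1$. By Schur's lemma $(R|_\rho)(R|_\rho)^*=1$. Since $\|R\|\le1$, this forces $R^*=(R|_\rho)^*$, which is the first assertion. In particular $\dim\rho\geq\dim\cG_m$.

For $k=1$, the upper bound on $\dim\rho$ holds because $\rho$ lies in a representation induced from a cuspidal one. For $k\ge2$, the ratio $\dim\rho^\circ/\dim\rho$ is the proportion of $g\in\GL_m(\F_p)$ for which $g\xi g^{-1}$ and its corner have coprime characteristic polynomials. This condition is the nonvanishing of a polynomial in $g$ of bounded degree, and it holds for at least one $g$. So the proportion is $\gg1$, and $\dim\rho\ll\dim\rho^\circ\le\dim\cG_m$.
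\end{proof}

For the rest of the section, let $(\pi,\sigma)$ be a local generic unitary pair of full level $p^k$, both members satisfying $(*)$. We use the $\psi$-model for $\pi$ and the $\bar\psi$-model for $\sigma$. Let $\rho\subset\pi^{(k)}$ and $\tau\subset\sigma^{(k)}$ be given by Lemma \ref{lemtype}. For $w\in\tau$, Schur orthogonality gives
\[\int_{K_n}|w|^2=\int_{K_n}\|R\sigma(\kappa)w\|^2\,d\kappa=c_\tau\|w\|^2,\qquad c_\tau=\frac{\dim\cG_n}{\dim\tau}\asymp1.\]
The function $\bar w|_{K_n}$ lies in $\cG_{n+1}$. Define
\[W_w=c_\tau^{-1/2}R^*(\bar w|_{K_n}),\qquad\cS=\{W_w:w\in\tau\}\subset\rho.\]
Then $\cS\cong\bar\tau$ as a representation of $K_n$, and $\|W_w\|=\|RW_w\|=\|w\|$. Therefore
\begin{equation}\label{kir}
W_w|_{G_n}=c_\tau^{-1/2}\,\bar w\cdot\mathbf 1_{U_nK_n}.
\end{equation}
For a column $x$ and a row $y$ of length $n$, put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $u^-(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$.

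\begin{lemma}\label{lemspread}
We have $L(s,\pi\times\sigma)=1$. Every $W\in\cS$ is an orthogonal sum of vectors $W^y$, $y\in(\Z/p^k)^n$, such that for $x\in\Z_p^n$
\[\pi(u(x))W^y=\psi(yx)W^y,\qquad\|W^y\|^2\ll p^{-kn}\|W\|^2.\]
The same holds with $u^-$ in place of $u$.
\end{lemma}

\begin{proof}
For $\kappa\in K_n$ with last row $y$ we have $W(\kappa u(x))=\psi(yx)W(\kappa)$. Modulo $p^k$, the $\kappa$ with a given primitive last row form one coset $P_n(\Z/p^k)\kappa_y$. There are $\asymp p^{kn}$ such cosets. So \eqref{kir} gives
\[\|W_w^y\|^2\ll p^{-kn}\|R\sigma(\kappa_y)w\|^2\le p^{-kn}\|w\|^2.\]

For the other statements, take any $W\in\pi^{(k)}$ and $w\in\sigma^{(k)}$, and put
\[I(s,W,w)=\int_{U_n\backslash G_n}W(h)w(h)|\det h|^{s-1/2}\,dh.\]
Let $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, with $w_0$ the antidiagonal permutation matrix, and define $\tilde w$ in the same way. By \cite[Theorem 2.7]{JPSS},
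\[\frac{I(1-s,\widetilde W,\tilde w)}{L(1-s,\tilde\pi\times\tilde\sigma)}=\pm\,\epsilon(s,\pi\times\sigma,\psi)\frac{I(s,W,w)}{L(s,\pi\times\sigma)},\]
and both quotients are Laurent polynomials in $p^{-s}$. The conductor is $p^{kn(n+1)}$ and $\psi$ has level $p^k$, so the $\epsilon$-factor is a nonzero constant.

By \eqref{cone}, $I(s,W,w)$ is a power series in $p^{-s}$ with constant term $\int_{K_n}Ww$. So the right side is a polynomial in $p^{-s}$. Likewise the left side is a polynomial in $p^s$. Both are therefore constant, and
\[I(s,W,w)=L(s,\pi\times\sigma)\int_{K_n}Ww,\qquad\int_{K_n}\widetilde W\tilde w=\pm\epsilon\int_{K_n}Ww.\]
Taking $W=W_w$ and using \eqref{kir}, we get $L(s,\pi\times\sigma)=1$.

Vectors of $\sigma^{(k)}$ orthogonal to $\tau$ vanish on $K_n$, by Lemma \ref{lemtype}. Hence the orthogonal complement of $\cS$ in $\pi^{(k)}$ consists of the $W$ with $\int_{K_n}Ww=0$ for all $w\in\sigma^{(k)}$. The map $W\mapsto\widetilde W$ is a multiple of an isometry. By the second identity, it carries $\cS$ to the corresponding space for $(\tilde\pi,\tilde\sigma)$, a pair that satisfies the same hypotheses. It also exchanges the roles of $u$ and $u^-$. This gives the last assertion.
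\end{proof}

The next lemma collects the rank one sums. We consider two groups $\Gamma$, each generated by two root groups isomorphic to $\F_p$ and a torus $T\cong\F_p^\times$.
\begin{itemize}
\item[(A)] $\Gamma=\GL_2(\F_p)$, $T=\{\diag(1,z)\}$ and $g_0=\left(\begin{smallmatrix}1+s&1\\s&1\end{smallmatrix}\right)$, where $s\ne0,-1$.
\item[(B)] $\Gamma$ is the Heisenberg group of order $p^3$, extended by $T$, which scales the two root groups by $z^{-1}$ and $z$. Here $g_0$ is the product of a generator of each root group.
\end{itemize}

\begin{lemma}\label{lemrankone}
Let $p\ge5$. Consider an irreducible representation of $\Gamma$ on which the root groups do not both act trivially. If $f_1,f_2$ are unit eigenvectors of $T$ with the same character $\omega$, then $\langle g_0f_1,f_2\rangle\ll p^{-1/2}$.
\end{lemma}

\begin{proof}
The eigenspaces have dimension at most $3$, so it suffices to bound the matrix entries in an orthonormal basis. All the character sums below are $O(\sqrt p)$ by Weil's theorem.

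(A) Up to a twist by the determinant, a principal series representation consists of homogeneous functions on $\F_p^2\setminus\{0\}$. An eigenspace of $T$ is spanned by a function $\chi_1(x)\chi_2(y)$ on $xy\ne0$ and possibly by functions supported on one axis. The element $g_0$ moves both axes off the axes. So the entries involving an axis are $O(p^{-1/2})$. The remaining entry is
\[\frac1{p-1}\sum_x\chi_1((1+s)x+s)\,\chi_2(x+1)\,\bar\chi_1(x).\]
The three linear forms have distinct zeros, so Weil's bound applies unless $\chi_1=\chi_2=1$. In that case the constituent to be considered is the Steinberg representation. Its $T$-fixed unit vectors are within $O(p^{-1/2})$ of functions supported on the axes, and the bound follows.

For the cuspidal representation attached to a character $\theta\neq\theta^p$ of $\F_{p^2}^\times$, the eigenspace is a line. The character value at a non-scalar element is $-\sum\theta(y)$, summed over the $y\in\F_{p^2}$ having the same trace and norm as its trace and determinant. The matrix $g_0\diag(1,z)$ has trace $1+s+z$ and determinant $z$. So the entry is
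\[-\frac1{p-1}\sum_{\mathrm N(y-1)=-s}\theta(y)\,\bar\omega(\mathrm Ny).\]
This is a Soto-Andrade sum \cite{Ka}. The character $\theta\cdot(\bar\omega\circ\mathrm N)$ is nontrivial. As $s\ne-1$, the conic $(y-1)(\bar y-1)=-s$ meets $y=0$ transversally at a point where $\bar y\ne0$. The associated Kummer sheaf is ramified there, so Weil's bound applies.

(B) Suppose the centre of the Heisenberg group acts nontrivially. Then the representation is realized on functions on $\F_p$. The root groups act by translations and by multiplication by additive characters, and $T$ acts by dilations times a character. The eigenvectors are the multiplicative characters $\chi$ and the delta function at $0$. The entries involving the latter are $O(p^{-1/2})$. The other entry has the form $(p-1)^{-1}\sum_x\psi'(x)\chi(x+1)\bar\chi(x)$, with $\psi'$ a nontrivial additive character.

If the centre acts trivially, the representation is induced from a nontrivial character of $\F_p^2$. The entry is then the normalized Kloosterman sum $(p-1)^{-1}\sum_{z\neq0}\psi'(\alpha z+\alpha'/z)$, with $(\alpha,\alpha')\ne(0,0)$.
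\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsum}]
We prove the theorem under $(*)$. Let $T=\{\diag(1,\dots,1,z):z\in\Z_p^\times\}$. It lies in the product of the centres of $K_{n+1}$ and $K_n$, so it acts on $\cS$ by a character. We must bound $\langle\pi(g)W_1,W_2\rangle$ for unit vectors $W_1,W_2\in\cS$.

\emph{The case $k=1$.} We may assume that both greatest common divisors are $1$, since otherwise the bound is trivial. We work modulo $p$. As $d\ne0$, we can write $g=u(x_0)u^-(y_0)m$ with $m$ block diagonal. Here $(x_0,y_0)\ne(0,0)$, and $s=y_0x_0$ satisfies $1+s=dd'\ne0$. Since $m$ preserves $\cS$, we may take $m=1$.

Consider the group generated by $u(\F_px_0)$, $u^-(\F_py_0)$ and $T$. If $s\ne0$, it is $\GL_2(\F_p)$, acting on the plane spanned by $x_0$ and the last basis vector, and $g$ is the element $g_0$ of (A). If $s=0$, it is a quotient of the group in (B), and $g$ is the image of $g_0$.

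Decompose $\rho$ under this group. Let $\mathrm{pr}$ be the projection onto the vectors fixed by both root groups. Lemma \ref{lemrankone} and the Cauchy--Schwarz inequality give
\[|\langle\pi(g)W_1,W_2\rangle|\ll p^{-1/2}+\|\mathrm{pr}\,W_1\|\,\|\mathrm{pr}\,W_2\|.\]
If $x_0\ne0$, then $\|\mathrm{pr}\,W_i\|^2\le\sum_{yx_0=0}\|W_i^y\|^2\ll p^{-1}$ by Lemma \ref{lemspread}. If $y_0\ne0$, we use $u^-$ instead.

\emph{The case $k\ge2$.} Put $l=\lfloor k/2\rfloor$. The elements $1+p^{k-l}X$ commute modulo $p^k$. Decompose $W_2$ according to their characters $\psi(p^{k-l}\tr\xi X)$, $\xi\in M_{n+1}(\Z/p^l)$. The squared norms of the components define a probability measure on the set of $\xi$. It is invariant under conjugation by $T$. Let $y$ be the lower left block of $\xi$ and $x$ its upper right block. By Lemma \ref{lemspread}, each value of $y$, and each value of $x$, has probability $\ll p^{-ln}$.

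Let $J_0=\diag(0,\dots,0,1)$ and $J=gJ_0g^{-1}=\binom bd(c,d')$. The vector $W_1$ is an eigenvector of $1+p^{k-l}\Z_pJ_0\subset T$. So $\pi(g)W_1$ is an eigenvector of $1+p^{k-l}\Z_pJ$. Hence, for some constant $\alpha_0$,
\[|\langle\pi(g)W_1,W_2\rangle|^2\le\operatorname{Prob}\bigl(\tr\xi J\equiv\alpha_0\bmod p^l\bigr).\]
Conjugate $\xi$ by the element of $T$ with entry $z$. The congruence becomes
\[(d'yb)\,z+(dcx)\,z^{-1}\equiv\alpha_1\pmod{p^l},\]
with $\alpha_1$ independent of $z$. If $\gcd(d'yb,p^l)=p^j$ with $j<l$, every solution lies within distance $p^{-(l-j)/2}$ of one of the two roots of a quadratic polynomial. So the proportion of solutions among the units is $\ll p^{-(l-j)/2}$. This is also true for $j=l$.

The probability that $p^j\geq p^i\gcd(d'b,p^l)$ is $\ll p^{-i}$. Summing over $i$, we get
\[|\langle\pi(g)W_1,W_2\rangle|^2\ll p^{-l/2}\gcd(d'b,p^l)^{1/2}.\]
The same holds with $dc$ in place of $d'b$. The smaller of the two greatest common divisors is at most $\gcd(dd',p^k)\gcd(b,c,p^k)$, and $l\ge k/3$. This proves the theorem.
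\end{proof}

\section{Global arguments}\label{sglob}

We prove Theorem \ref{thmlevel} with the condition $(q,6)=1$ replaced by the weaker condition that $\pi_p$ and $\sigma_p$ satisfy $(*)$ for all $p\mid q$. We may assume that $q$ is large.

Let $G=\GL_{n+1}$ with centre $Z$, let $H=\GL_n$, and let $M=HZ$ be the block diagonal subgroup. Put $[H]=H(\Q)\backslash H(\A)$ and $Q=q^{n(n+1)/2}$. We write $A\lp B$ if $A\ll_\varepsilon q^\varepsilon B$ for all $\varepsilon>0$. In particular, a product over $p\mid q$ of bounded constants is $\lp1$. From now on $\rho$, $\tau$, $\cS$ and $\cK$ denote the tensor products over $p\mid q$ of the objects of Section \ref{sloc}. Thus $\dim\rho\lp Q$.

Let $\psi_\Q$ be the standard character of $\A/\Q$. We choose factorizable cusp forms $\varphi\in\pi$ and $\varphi'\in\sigma$ by specifying their Whittaker functions for $\psi_\Q$ and $\bar\psi_\Q$.
\begin{itemize}
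\item Outside $\Sigma$ and $q$, take the spherical vectors with value $1$ at the identity.
\item For $v\in\Sigma$, fix $W_v'$ with $W'_v(1)\ne0$. Choose $W_v$ with $W_v|_H=\eta_v\overline{W'_v}$, where $\eta_v\ge0$ is smooth and compactly supported on $U_n\backslash H$, and $\eta_v(1)>0$. At finite places take $\eta_v=\mathbf 1_{U_nK_n}$. This is possible because the Kirillov model contains all smooth functions compactly supported modulo $U_n$ \cite{GK,Ja,Ke}. Under an unramified twist we twist these vectors, which changes none of the estimates below.
\item For $p\mid q$, apply Section \ref{sloc} with $\psi(x)=\psi_{\Q,p}(x/q)$, and choose a unit vector $w\in\tau_p$. Take the unit vectors proportional to $g\mapsto W_w(ag)$ and $h\mapsto w(ah)$, where $a=\diag(q^n,\dots,q,1)$.
\end{itemize}

For $p^k\,\|\,q$, left translation by $a$ multiplies integrals over $U_n\backslash G_n$ by $\Delta_n$ and integrals over $U_{n-1}\backslash G_{n-1}$ by $\Delta_{n-1}$, where $\Delta_m=p^{-k(m^3-m)/6}$. By \eqref{kir}, the local Rankin--Selberg integral of our two vectors is therefore supported on $|\det h|_p=p^{kn(n+1)/2}$. Its value at the central point is
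\[(c_\tau\Delta_n/\Delta_{n-1})^{1/2}\asymp p^{-kn(n-1)/4}\asymp(\dim\tau_p)^{-1/2}.\]

Fix a nonzero function $V_0\geq0$ in $C_c^\infty(\R_{>0})$. For $Y>0$ put
\[\Psi(h)=\varphi'(h)\,V_0(|\det h|/Y).\]
Let $\lambda(m)$ be the coefficients of the partial $L$-function $L^\circ(s)$ of $\pi\times\sigma$, with the factors at $\Sigma$ and $q$ removed. The Rankin--Selberg unfolding gives
\begin{equation}\label{period}
\int_{[H]}\varphi\Psi=\kappa_q\,A(Q/Y),\qquad A(X)=\sum_m\frac{\lambda(m)}{\sqrt m}V\Bigl(\frac mX\Bigr),\qquad|\kappa_q|^{-2}\lp\dim\tau.
\end{equation}
Here $V(r)=\int_{U_n(\R)\backslash H(\R)}W_\infty W'_\infty(h)V_0(|\det h|/r)\,dh$ is a fixed nonzero, nonnegative function in $C_c^\infty(\R_{>0})$.

To $g\in\GL_m(\A)$ attach the lattice $\Lambda_g=\Q^m\cap g_f\widehat\Z^m$, with the norm $|g_\infty^{-1}\mathbf v|$. Its dual $\Lambda_g^*$ is a lattice of row vectors, of covolume $|\det g|$. For $g\in G(\A)$, let $N(g)$ and $N^*(g)$ be the numbers of vectors of length at most $1$ in $\Lambda_g$ and $\Lambda_g^*$. Put
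\[B(g)=N(g)N^*(g).\]
A lattice with successive minima $t_i$ has $\asymp\prod_i\max(1,r/t_i)$ vectors of length at most $r$, and the minima of its dual are $\asymp1/t_i$. For $x\in H(\A)\subset G(\A)$ we have an orthogonal decomposition $\Lambda_x=\Lambda_x^H\oplus\Z\mathbf e$, where $\mathbf e$ is the last basis vector.

\begin{lemma}\label{lemcusp}
We have $\|\varphi\|\lp1$ and $\|\varphi'\|\lp1$. The first bound remains true if $W_\infty$ is replaced by any other fixed smooth vector. Moreover,
\[\int_{[H]}|\Psi(x)|^2B(x)\,dx\lp\max(Y,Y^{-1}).\]
\end{lemma}

\begin{proof}
On $\GL_m(\A)$ consider the mirabolic Eisenstein series
\[E(x,s)=\sum_{0\ne\mathbf v\in\Lambda_x^*}\bigl(|\mathbf v|/|\det x|^{1/m}\bigr)^{-ms}.\]
Let $\phi$ be a factorizable form in a cuspidal representation $\Pi$, normalized and spherical outside $\Sigma$ and $q$. By \cite{JS1}, the integral of $|\phi|^2E(\cdot,s)$ modulo the centre is a constant times
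\[L^\circ(s,\Pi\times\tilde\Pi)\prod_{v\in\Sigma\text{ or }v\mid q}\zeta_v(ms)\int_{K_v}\int_{U_{m-1}\backslash G_{m-1}}|W_v(g\kappa)|^2|\det g|^{s-1}\,dg\,d\kappa,\]
where we set $\zeta_\infty=1$. The local integrals converge for $s\geq1$.

Take $\phi=\varphi$ or $\varphi'$, and $s=1+\varepsilon$. The conductor of $\Pi$ is $\ll q^m$. Li's bound $L(1+\varepsilon,\Pi\times\tilde\Pi)\ll_\varepsilon C(\Pi)^\varepsilon$ \cite{Li}, with $C(\Pi)$ the analytic conductor, controls the first factor. The factors in $\Sigma$ are fixed. For $p^k\,\|\,q$, \eqref{cone} shows that $|\det g|_p\le p^{km^2}$ on the support, so the local integral is at most $p^{km^2\varepsilon}\|W_p\|^2$. Hence the whole integral is $\ll q^{O(\varepsilon)}$. Since $E\gg1$ by Minkowski's theorem, the bounds for the norms follow.

The same estimate holds for $\phi(x)=\varphi'({}^tx^{-1})$. Its components at $p\mid q$ again have level $p^k$. The product of their norms is $\asymp1$, as one sees by comparing the residues at $s=1$ and using $\|\phi\|=\|\varphi'\|$.

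Now let $x$ lie in the support of $\Psi$. Let $t_1\le\dots\le t_n$ be the successive minima of $\Lambda_x^H$ after rescaling to covolume one. Then
\[B(x)\ll\max(Y,Y^{-1})\prod_i\max(t_i,t_i^{-1}).\]
Suppose that exactly $j$ of the $t_i$ are less than $1$. Since $\prod t_i\asymp1$, the last product is $\ll t_1^{-2j}$ and also $\ll t_n^{2(n-j)}$. One of $j$ and $n-j$ is at most $n/2$. So the product is
\[\ll t_1^{-n}+t_n^n\ll E({}^tx^{-1},1+\varepsilon)+E(x,1+\varepsilon).\]
This gives the last assertion.
\end{proof}

We turn to the amplifier. Let $\ell$ be an unramified prime and $\nu\in\Z^m$ a weight of bounded size. Put $\langle\nu\rangle=\frac12\sum_{i<j}|\nu_i-\nu_j|$. Let $T_\nu$ be $\ell^{-\langle\nu\rangle}$ times the characteristic function of the double coset of $\diag(\ell^{\nu_i})$. We use the following facts \cite[Chapter V]{Mac}.
\begin{itemize}
\item The total mass of $T_\nu$ is $\asymp\ell^{\langle\nu\rangle}$.
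\item A convolution $T_\nu*T_{\nu'}$ is a combination of boundedly many $T_{\nu''}$, with bounded coefficients.
\item The Satake transform of $T_\nu$ has bounded coefficients, and its exponents lie in the convex hull of the permutations of $\nu$.
\end{itemize}
The Satake parameters of $\sigma_\ell$ have absolute value between $\ell^{-1/2}$ and $\ell^{1/2}$ \cite{JS1}. So the eigenvalue $\lambda_\sigma(T_\mu)$ is $\ll\ell^{|\mu|/2}$, where $|\mu|=\sum|\mu_i|$. Let $\Xi$ be the normalized spherical function of $\sigma_\ell$. For a Hecke operator $T\geq0$ on $G(\Q_\ell)$, put
\[\mathcal I(T)=\int_{H(\Q_\ell)}\int_{Z(\Q_\ell)}T(zh)\,|\Xi(h)|\,dz\,dh.\]

\begin{lemma}\label{lemamp}
Let $L$ be a fixed positive power of $q$. There is a set $\mathcal L$ of primes in $[L,2L]$, outside $\Sigma$ and prime to $q$, with $|\mathcal L|\gg L/\log L$. There is also a weight $\nu\in\{(1,0,\dots,0),\,(1,0,\dots,0,-1)\}$ such that, for $\ell\in\mathcal L$, the operator $T_\ell=T_\nu$ at $\ell$ satisfies
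\[|\lambda_\pi(T_\ell)|\ge\tfrac12,\qquad\mathcal I(T_\ell)+\mathcal I(T_\ell^*)\lp L^{-1/2},\qquad\mathcal I(T_\ell*T_\ell^*)\ll1.\]
\end{lemma}

\begin{proof}
On $\GL_m$, the two weights have eigenvalues $\lambda(\ell)$ and
\[|\lambda(\ell)|^2-(1+\ell^{-1}+\dots+\ell^{1-m}),\]
where $\lambda(\ell)$ is the standard Hecke eigenvalue. For $\pi$, one of these has absolute value at least $\frac12$. By Li's bound, $\sum_{\ell\le2L}|\lambda_\sigma(\ell)|^2\lp L$. So we can choose $\mathcal L$ with a common $\nu$ and with $\lambda_\sigma(\ell)\lp1$.

For $\mu\in\Z^n$ we have $\langle(\mu,0)\rangle=\langle\mu\rangle+|\mu|/2$. Hence, for any bounded weight $\nu'$,
\[\mathcal I(T_{\nu'})=\sum_\mu\ell^{-|\mu|/2}\,|\lambda_\sigma(T_\mu)|.\]
The sum is over the dominant $\mu$ for which $(\mu,0)$ is a permutation of $\nu'$ plus a constant vector. It is $\ll1$, which gives the last bound.

For $T_\ell$ and $T_\ell^*$, every such $\mu$ is nonzero. Up to a constant vector it is $0$, $(1,0,\dots,0)$, $(0,\dots,0,-1)$ or $(1,0,\dots,0,-1)$. So the sum is $\ll\ell^{-1/2}(1+|\lambda_\sigma(\ell)|^2)$.
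\end{proof}

Take $L=q^{2\delta}$. For $\ell_1,\ell_2\in\mathcal L$, put $D=\ell_1\ell_2$, and write $T_{\ell_1}*T_{\ell_2}^*$ as a combination of single cosets $g_iG(\widehat\Z)$. The coefficients are nonnegative and their sum is $\ll L^{2n}$. For each $i$ and each $x\in H(\A)$:
\begin{itemize}
\item $|\det g_i|\asymp1$ and $\Lambda_{xg_i}\subset D^{-1}\Lambda_x$;
\item $\Lambda_x\cap\Lambda_{xg_i}$ has index at most $D$ in $\Lambda_x$;
\item the same two statements about lattices hold for the duals.
\end{itemize}
Fix a compact neighbourhood $\Omega$ of $1$ in $G(\R)$ on which the lower right entries of $g$ and $g^{-1}$ do not vanish. Define $F_i$ on $G(\A)$ by $F_i(g)=\|\cK(g_q)\|$ for $g\in\Omega\,g_iG(\widehat\Z)$, and $F_i=0$ elsewhere. Here $g_q$ is the component of $g$ at the primes dividing $q$.

\begin{lemma}\label{lemcount}
Let $x\in H(\A)$ with $|\det x|\asymp Y$. Then
\[\sum_{\substack{\gamma\in G(\Q)/M(\Q)\\\gamma\notin M(\Q)}}\ \int_{\substack{y\in H(\A)\\|\det y|\asymp Y}}\int_{Z(\A)}\frac{F_i(x^{-1}\gamma yz)}{B(y)}\,dz\,dy\lp\Theta,\]
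where $\Theta=q^{-1/2}$ if $q$ is prime and $\Theta=q^{-1/12}L^{5/2}$ otherwise.
\end{lemma}

\begin{proof}
For a given $\gamma$, any two elements $yz$ in the support differ by an element of the fixed compact set $\Omega^{-1}\Omega\,G(\widehat\Z)$. So the support has volume $\ll1$.

Take a point $(y,z)$ of the support. After multiplying $\gamma$ by a rational scalar, we may assume $z\in\R_{>0}\times\widehat\Z^\times$. Comparing determinants gives $z_\infty\asymp1$. The lattices $\Lambda_{\gamma yz}$ and $\Lambda_{xg_i}$ coincide as sets, and their norms are equivalent. Hence $B(y)\asymp B(xg_i)$. Moreover
\[\mathbf v=\gamma\mathbf e=\binom bd\in\Lambda_{xg_i},\qquad\mathbf v^*={}^t\mathbf e\,\gamma^{-1}=(c,d')\in\Lambda_{xg_i}^*\]
both have length $\ll1$. The pair $(\mathbf v,\mathbf v^*)$ determines the coset $\gamma M(\Q)$, and $(b,c)\ne(0,0)$ because $\gamma\notin M(\Q)$.

Both $d$ and $d'$ lie in $D^{-1}\Z$ and are $\ll1$. By the choice of $\Omega$ they are nonzero. So $D^2dd'$ is a nonzero integer of size $\ll D^2$, and $D$ is prime to $q$. Let $r$ be the largest divisor of $q$ with $b\in rD^{-1}\Lambda_x^H$ and $c\in rD^{-1}(\Lambda^H_x)^*$. Put $g=x^{-1}\gamma yz$. At $p\mid q$, the last column of $g_p$ is $z_px_p^{-1}\mathbf v$ and the last row of $g_p^{-1}$ is $z_p^{-1}\mathbf v^*x_p$. Theorem \ref{thmsum} therefore gives
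\[\|\cK(g_q)\|\lp q^{-1/12}D^{1/2}r^{1/4}\]
throughout the support. If $q$ is prime, then $D^2dd'\ll L^4$ is prime to $q$. In that case $\|\cK(g_q)\|\ll q^{-1/2}$ when $r=1$, and $\|\cK(g_q)\|\le1$ when $r=q$.

We claim that the number of pairs $(\mathbf v,\mathbf v^*)$ with a given $r$ is
\[\ll B(xg_i)\min(1,D^3/r).\]
The bound $B(xg_i)$ is clear. Let $r\ge D$, and suppose $b\ne0$; the case $c\ne0$ is symmetric. Then $Db/r$ is a nonzero vector of $\Lambda_x^H$ of length $\ll D/r$. There are $\ll N(x)D/r$ such vectors. There are $\ll D$ choices of $d$ and $\ll N^*(xg_i)$ choices of $\mathbf v^*$. Finally $N(x)\ll D\,N(xg_i)$, by the bound on the index. This proves the claim.

Summing over $r\mid q$, we get the bound $\lp q^{-1/12}D^{5/4}$ in general. For prime $q$ we get $\ll q^{-1/2}+L^6/q$. This is $\ll q^{-1/2}$, because $L=q^{1/(4n+4)}\le q^{1/12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlevel}]
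The main step is to show that
\begin{equation}\label{goal}
|A(Q/Y)|^2\lp Q/L\qquad\text{for }L^{-1}\le Y\le L.
\end{equation}

By the Dixmier--Malliavin theorem \cite{DM}, $W_\infty$ is a finite sum of vectors $\pi_\infty(f_\infty)W$, with $W$ smooth and $f_\infty\in C_c^\infty(G(\R))$ supported as close to $1$ as we like. We arrange that each $f_\infty*f_\infty^*$ is supported in $\Omega$. We treat one summand at a time. Let $\varphi_1$ be the cusp form obtained from $\varphi$ by replacing $W_\infty$ with $W$.

Complete $f_\infty$ to a test function $f$ on $G(\A)$ as follows.
\begin{itemize}
\item At finite $v\in\Sigma$, use the idempotent of a fixed open subgroup of $G(\Z_v)$ that fixes $W_v$.
\item At $q$, use the function $f_q(g)=\dim\rho\cdot\langle W_q,\pi(g)W_q\rangle$ on $\prod_{p\mid q}G(\Z_p)$, where $W_q\in\cS$ is our chosen unit vector. This is a self-adjoint idempotent that fixes $W_q$.
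\item At the other primes, use $\sum_{\ell\in\mathcal L}c_\ell T_\ell$, where $|c_\ell|=1$ and $c_\ell\lambda_\pi(T_\ell)>0$.
\end{itemize}
Then $\pi(f)\varphi_1$ is the chosen summand of $\varphi$, multiplied by a scalar $\ge|\mathcal L|/2$.

Let $\omega$ be the central character of $\pi$, and put $F(g)=\int_{Z(\A)}(f*f^*)(zg)\,\omega(z)\,dz$. Write $\pi(f)\varphi_1$ as the integral of $\varphi_1$ against the automorphic kernel of $f$, and apply the Cauchy--Schwarz inequality on $Z(\A)G(\Q)\backslash G(\A)$. This gives
\begin{equation}\label{pretrace}
\Bigl|\int_{[H]}(\pi(f)\varphi_1)\Psi\Bigr|^2\le\|\varphi_1\|^2\iint_{[H]^2}\Psi(x)\overline{\Psi(y)}\sum_{\gamma\in G(\Q)/Z(\Q)}F(x^{-1}\gamma y)\,dx\,dy.
\end{equation}
Everything converges because $\Psi$ decays rapidly. Split the double integral as $I_0+I_1$, where $I_0$ collects the $\gamma\in M(\Q)$.

Since $M/Z\cong H$, unfolding gives
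\[I_0=\int_{H(\A)}F(h)\int_{[H]}\Psi(x)\overline{\Psi(xh)}\,dx\,dh.\]
The inner integral is $\ll|\langle\varphi',\sigma(h)\varphi'\rangle|$, which is $\|\varphi'\|^2$ times a product of normalized local matrix coefficients. So $I_0$ is bounded by a sum, over $\ell_1,\ell_2\in\mathcal L$, of products of local integrals. The places in $\Sigma$ contribute $O(1)$. At $q$, the integral is over $\prod_{p\mid q}H(\Z_p)$, and it is at most $\dim\rho/\dim\tau$ by Schur orthogonality. Lemmas \ref{lemcusp} and \ref{lemamp} now give
\begin{equation}\label{diagonal}
I_0\lp\frac{\dim\rho}{\dim\tau}\bigl(|\mathcal L|+|\mathcal L|^2L^{-1}\bigr)\ll\frac{\dim\rho}{\dim\tau}\,L.
\end{equation}

In $I_1$, replace $x,y$ by $x\kappa_1,y\kappa_2$ and average over $\kappa_1,\kappa_2\in\prod_{p\mid q}H(\Z_p)$. This replaces $\Psi(x)\overline{\Psi(y)}f_q(g)$ by $\dim\rho\cdot\langle W_x,\pi(g)W_y\rangle$, where
\[W_x=\int\Psi(x\kappa)\,\pi(\kappa)W_q\,d\kappa\in\cS.\]
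Put $\mathfrak m(x)^2=\int|\Psi(x\kappa)|^2\,d\kappa$. Schur orthogonality gives $\|W_x\|^2\le\mathfrak m(x)^2/\dim\tau$. Hence
\[|I_1|\le\frac{\dim\rho}{\dim\tau}\iint_{[H]^2}\mathfrak m(x)\,\mathfrak m(y)\,\mathfrak K(x,y)\,dx\,dy.\]
Here $\mathfrak K$ is the kernel obtained by taking absolute values away from $q$, using $\|\cK(\cdot)\|$ at $q$, integrating over $Z(\A)$, and summing over $\gamma\notin M(\Q)$. It is symmetric in $x$ and $y$. We use the inequality
\[2\,\mathfrak m(x)\mathfrak m(y)\le\mathfrak m(x)^2\frac{B(x)}{B(y)}+\mathfrak m(y)^2\frac{B(y)}{B(x)}.\]
There are $\ll L^2$ pairs $(\ell_1,\ell_2)$, and for each of them the cosets $g_i$ have total weight $\ll L^{2n}$. So, for $|\det x|\asymp Y$, Lemma \ref{lemcount} gives
\[\int_{|\det y|\asymp Y}\mathfrak K(x,y)\,B(y)^{-1}\,dy\lp L^{2n+2}\Theta.\]
The function $B$ is right invariant under $H(\widehat\Z)$, so $\int\mathfrak m^2B=\int|\Psi|^2B$. This is $\lp L$ by Lemma \ref{lemcusp}. Therefore
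\begin{equation}\label{off}
I_1\lp\frac{\dim\rho}{\dim\tau}\,L^{2n+3}\Theta.
\end{equation}

Combining \eqref{period}, \eqref{pretrace}, \eqref{diagonal} and \eqref{off}, the factors $\dim\tau$ cancel, and we obtain
\[|A(Q/Y)|^2\lp Q\,\bigl(L^{-1}+L^{2n+1}\Theta\bigr).\]
The two terms are equal for $L=q^{2\delta}$. Indeed, $L^{2n+2}=q^{1/2}$ in the prime case, and $L^{2n+9/2}=q^{1/12}$ otherwise. This proves \eqref{goal}.

It remains to pass to the central value. The coefficients satisfy
\[|\lambda(m)|^2\le\lambda_{\pi\times\tilde\pi}(m)\,\lambda_{\sigma\times\tilde\sigma}(m),\]
by Cauchy's identity for Schur functions. So Li's bound gives $L^\circ(s)\lp1$ on $\operatorname{Re}s=1+\varepsilon$. The local factors at $q$ are trivial by Lemma \ref{lemspread}, and the conductor is $\asymp Q^2$. The functional equation then gives $L^\circ(s)\ll Q^{1+O(\varepsilon)}|s|^{O(1)}$ on $\operatorname{Re}s=-\varepsilon$. As $L^\circ$ is entire, Mellin inversion yields
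\[A(X)\ll q^{O(\varepsilon)}\min\bigl(X,\,Q^2/X\bigr)^{1/2+\varepsilon}.\]
We use this outside $Q/L\le X\le QL$, and \eqref{goal} inside that range. For $|s|\le\varepsilon$ we get
\[L^\circ(\tfrac12+s)\int_0^\infty V(r)r^s\,\frac{dr}r=\int_0^\infty A(X)X^{-s}\,\frac{dX}X\ll q^{O(\varepsilon)}(Q/L)^{1/2}.\]
The integral of $V$ is $\gg1$ when $\varepsilon$ is small.

The local factors at the finite places of $\Sigma$ have boundedly many poles near $\frac12$. Choose a circle about $\frac12$, of radius between $\varepsilon/2$ and $\varepsilon$, that stays at distance $\gg\varepsilon$ from these poles. On this circle $L(s,\pi\times\sigma)\ll_\varepsilon q^{O(\varepsilon)}(Q/L)^{1/2}$. The maximum principle gives the same bound at $\frac12$. Since $(Q/L)^{1/2}=q^{n(n+1)/4-\delta}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwist}]
Let $\Sigma_0$ consist of $\infty$, $2$, $3$ and the primes where $\pi$ or $\sigma$ ramifies. Choose $k_0\geq2$ so large that the following hold for every prime $p\in\Sigma_0$.
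\begin{itemize}
\item Both $\pi_p$ and $\sigma_p$ have nonzero vectors of level $p^{k_0-1}$.
\item If $\chi_p$ has conductor $p^k$ with $k\ge k_0$, then $\pi_p\times\sigma_p\otimes\chi_p$ has conductor $p^{kn(n+1)}$.
\end{itemize}
The second condition can be met by \cite{JS2}. For $p\notin\Sigma_0$, the same formula for the conductor holds for every $k\ge1$.

Remove from $q$ the primes of $\Sigma_0$ whose exponent is less than $k_0$. This leaves $q'\asymp q$, and $q'=q$ if $q$ is a large prime. Let $\Sigma$ consist of the places of $\Sigma_0$ that do not divide $q'$. Then the pair $(\pi,\,\sigma\otimes\chi|\cdot|^{it})$ has full level at every prime power exactly dividing $q'$, and it satisfies $(*)$ there. There are finitely many possibilities for $\Sigma$ and for the components in $\Sigma$, up to unramified twists at the finite places. So the form of Theorem \ref{thmlevel} proved above applies with a uniform constant.
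\end{proof}

\end{document}
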